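\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}

\begin{document}

\title{The large sieve for quadratic nebentypus and for class group characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq2$. We show that the large sieve constant for the newforms of weight $k$, level $|D|$ and nebentypus $\chi_D$, where $D$ runs over the fundamental discriminants with $|D|\leq Q$, is
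$(QN)^{o(1)}(Q^2+Q^{3/2}N^{1/2}+QN^{3/4}+N)$ for sums of length $N$. The upper bound also holds in weight one. As a consequence, the large sieve constant for the non-real class group characters of the imaginary quadratic fields with $|D|\leq Q$ is $(QN)^{o(1)}(Q^{3/2}N^{1/2}+N)$. A bound of this strength was previously known only under the Lindel\"of Hypothesis.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}
For a finite family $\mathcal S$ of cusp forms on $GL_2$ with Hecke eigenvalues $\lambda_f(n)$, the large sieve constant $\Delta(\mathcal S,N)$ is the least number such that
$$\sum_{f\in\mathcal S}\Big|\sum_{n\leq N}a_n\lambda_f(n)\Big|^2\leq\Delta(\mathcal S,N)\sum_{n\leq N}|a_n|^2$$
for all complex $a_n$. The best conceivable order is $|\mathcal S|+N$. For a fixed level and nebentypus, bounds of this quality go back to Deshouillers--Iwaniec \cite{DI}; see Duke \cite{Du} for weight one.

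The large sieve problem in the level aspect is to find the order of $\Delta(\mathcal S,N)$ when the level varies up to $Q$. Duke--Kowalski \cite{DK} approached it by duality and Rankin--Selberg theory. Their bound was improved by Thorner--Zaman \cite{TZ} and Pascadi--Thorner \cite{PT}, and for a fixed weight it now reads
\begin{equation}\label{PT}
\Delta(\mathcal S,N)\ll_\epsilon(QN)^\epsilon(N+Q^2|\mathcal S|).
\end{equation}
Young \cite{Yo} proved an optimal inequality for self-dual Eisenstein series of varying level. The order $|\mathcal S|+N$ is not always the truth. It fails for $\Gamma_1(q)$ by Iwaniec--Li \cite{IL}, and for cubic and quartic characters by Dunn--Radziwi\l\l\ \cite{DR} (for cubic characters, under GRH) and de Faveri--Dunn--Hoffstein \cite{DDH}; see also de Faveri \cite{dF}.

The forms with primitive quadratic nebentypus are of particular interest, because they include the theta series of class group characters. For the non-real class group characters of discriminants $-Q\leq D<0$, $8\nmid D$, Ditchen \cite[Lemma 3.2]{Di} obtained the constant $N+Q^{5/2}N^{1/2}$, up to logarithms and $Q^\epsilon$. He showed that the Lindel\"of Hypothesis for Rankin--Selberg $L$-functions would give $N+Q^{3/2}N^{1/2}$, and raised the question of an improvement that uses no subconvexity bounds \cite[Section 3]{Di}.

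In this paper we determine the order of the large sieve constant, for all $Q$ and $N$, both for the forms with primitive quadratic nebentypus and for class group characters.

\subsection{Main Results}
Throughout, $D\neq1$ is a fundamental discriminant and $\chi_D$ is its Kronecker symbol. For $(-1)^kD>0$, let $S_k(D)$ be the space of holomorphic cusp forms of weight $k$, level $|D|$ and nebentypus $\chi_D$. Let $H_k(D)$ be its basis of newforms, and let $\mathcal F_k(Q)$ be the union of the $H_k(D)$ with $|D|\leq Q$. We write $x\sim X$ for $X\leq x<2X$. Further notation is in Section \ref{prelim}.

\begin{pro}\label{main}
Let $k\geq1$ and $Q,N\geq1$. For each $D$ with $|D|\sim Q$ and $(-1)^kD>0$, let $F_D(z)=\sum_{n\geq1}\rho_D(n)n^{(k-1)/2}e(nz)$ be any element of $S_k(D)$. Then
$$\sum_{n\leq N}\Big|\sum_D\rho_D(n)\Big|^2\ll_{k,\epsilon}(QN)^\epsilon\Big(Q+(QN)^{1/2}+N^{3/4}+\frac NQ\Big)\sum_D\langle F_D,F_D\rangle.$$
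\end{pro}

\begin{thm}\label{thmA}
For $k\geq1$ and $Q,N\geq1$ we have
$$\Delta(\mathcal F_k(Q),N)\ll_{k,\epsilon}(QN)^\epsilon\big(Q^2+Q^{3/2}N^{1/2}+QN^{3/4}+N\big).$$
If $k\geq2$ and $Q\geq Q_0(k)$, then also
$$\Delta(\mathcal F_k(Q),N)\gg_{k,\epsilon}(QN)^{-\epsilon}\big(Q^2+Q^{3/2}N^{1/2}+QN^{3/4}+N\big).$$
\end{thm}

\begin{rem}
The four terms dominate in turn, with transitions at $N=Q$, $Q^2$ and $Q^4$. Summing the fixed level inequality gives $Q^2+QN$, and \eqref{PT} gives $N+Q^4$. Theorem \ref{thmA} improves on both for $Q^{1+\delta}\leq N\leq Q^{4-\delta}$.
\end{rem}

\begin{rem}
For $k\geq2$ we have $|\mathcal F_k(Q)|=Q^{2+o(1)}$, so the order $|\mathcal S|+N$ fails throughout that range. Moreover, \eqref{PT} gives $\Delta(\mathcal S,N)\ll N^{1+\epsilon}$ for $N\geq Q^2|\mathcal S|$, and Theorem \ref{thmA} shows that this threshold cannot in general be lowered by a power of $Q$.
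\end{rem}

Let $\mathcal C(Q)$ be the set of class group characters $\chi$ with $\chi^2\neq1$ of the fields $\mathbb Q(\sqrt D)$, $-Q\leq D<0$. Put $\lambda_\chi(n)=\sum_{\mathrm N\mathfrak a=n}\chi(\mathfrak a)$.

\begin{thm}\label{thmB}
For $Q\geq23$ and $N\geq1$ we have
$$(QN)^{-\epsilon}\big(Q^{3/2}N^{1/2}+N\big)\ll_\epsilon\Delta(\mathcal C(Q),N)\ll_\epsilon(QN)^{\epsilon}\big(Q^{3/2}N^{1/2}+N\big).$$
\end{thm}

\begin{rem}
Thus, up to $(QN)^\epsilon$, Ditchen's conditional bound holds unconditionally and is best possible. The bound \eqref{PT} gives $N+Q^{7/2}$ for this family. The constant in the lower bound is ineffective, since we use Siegel's theorem.
\end{rem}

These results rest on a large sieve inequality for the set $\V$ of primitive vectors of $\Z^2$. For $n\geq1$, let $\psi_n$ be the Jacobi symbol modulo the odd part of $n$. If $v,v'\in\V$ and $n\mid\det(v,v')$, then $v\equiv\lambda v'\pmod n$ for a unique unit $\lambda$ modulo $n$, and we put $\sigma_n(v,v')=\psi_n(\lambda)$. Otherwise we put $\sigma_n(v,v')=0$. Let
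$$E_n(\alpha)=\sum_{v,v'\in\V}\sigma_n(v,v')\alpha_v\overline{\alpha_{v'}}.$$
A \emph{body} is a compact convex set $K=-K\subset\R^2$ with non-empty interior. It has \emph{type} $(A,Y)$ if its area is at most $A$ and it contains no point $tv$ with $0\neq v\in\Z^2$ and $t>Y$. The symbol $\flat$ restricts a sum to odd squarefree numbers.

\begin{thm}\label{thmC}
Let $Q>1/2$, and let $\alpha$ be supported on the primitive vectors in a body of type $(A,Y)$. Put $P=2+Q+A+Y$. Then
\begin{align}
\sumflat_{q\sim Q}E_q(\alpha)&\ll_\epsilon P^\epsilon\big(Q+(QA)^{1/2}+(AY)^{1/2}+AQ^{-1}\big)\|\alpha\|^2,\label{C1}\\
\sum_{n\sim Q}E_n(\alpha)&\ll_\epsilon P^\epsilon\big(Q+(QA)^{1/2}+(AY)^{1/2}+AQ^{-1/2}\big)\|\alpha\|^2.\label{C2}
\end{align}
\end{thm}

\begin{rem}
Theorem \ref{thmC} is a quadratically twisted analogue of Young's large sieve for rationals \cite{Yo}. Like Young, we use a recursion modelled on Heath-Brown's \cite{HB}, and the passage to the complementary divisor from \cite{CIS}. The exchange of a level with a complementary modulus already occurs in \cite{DI}. In our setting the twist survives this exchange because of quadratic reciprocity (Lemma \ref{recip}).
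\end{rem}

\subsection{The Structure of this Paper}
Section \ref{prelim} collects notation and lemmas. Section \ref{deduce} derives Theorems \ref{thmA} and \ref{thmB} from Proposition \ref{main}. The proof of that proposition is outlined in Section \ref{sketch} and given in Section \ref{proof}. It uses an estimate for sums over boxes and Theorem \ref{thmC}, which are proved in Sections \ref{boxes} and \ref{sieve}.

\section{Preliminaries}\label{prelim}

We put $e(x)=e^{2\pi ix}$. In each statement, $P$ is $2$ plus the sum of the size parameters that occur in it, and $U\lp V$ means that $U\ll_\epsilon P^\epsilon V$ for every $\epsilon>0$. Implied constants may depend on $k$. We use the duality principle \cite[Chapter 7]{IK} freely.

\subsection{Automorphic Forms and Normalizations}
Let $z=x+iy$, $d\mu=y^{-2}dx\,dy$ and $\langle F,F\rangle=\int_{\Gamma_0(|D|)\backslash\mathbb H}|F|^2y^k\,d\mu$. Since $\chi_D$ is primitive, $H_k(D)$ is an orthogonal basis of $S_k(D)$. We write $f\in H_k(D)$ as $f(z)=\sum\lambda_f(n)n^{(k-1)/2}e(nz)$ with $\lambda_f(1)=1$. The following facts are standard (see \cite[Chapters 5 and 14]{IK} and \cite{Iw}):
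\begin{equation}\label{facts}
|\lambda_f(n)|\leq\tau(n),\qquad|\lambda_f(p)|=1\ \ (p\mid D),\qquad\langle f,f\rangle\ll_\epsilon|D|^{1+\epsilon},\qquad\sum_{n\leq N}|\lambda_f(n)|^2\gg_fN.
\end{equation}
For $k\geq2$ and $|D|$ prime we have $|H_k(D)|=(k-1)|D|/12+O(1)$.

If $\chi\in\mathcal C(Q)$ has discriminant $D$, then the $\lambda_\chi(n)$ are real and are the coefficients of a form in $H_1(D)$. This form determines $\chi$ up to conjugation.

\subsection{The Voronoi Formula and Heath-Brown's Inequality}
Fix a smooth $V\geq0$, supported in $[1/2,3/2]$ and equal to $1$ on $[3/4,5/4]$. Put
$$\widetilde V(y)=2\pi\int_0^\infty V(x)J_{k-1}(4\pi\sqrt{xy})\,dx,$$
so that $\widetilde V(y)\ll_B(1+y)^{-B}$ for every $B$. The next lemma is \cite[Theorem A.4]{KMV}, applied to the sum on the right.

\begin{lem}\label{vor}
Let $k\geq2$ and $f\in H_k(D)$. There is $\eta_f$ with $|\eta_f|=1$ such that, for $(c,aD)=1$ and $N>0$,
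$$\sum_n\overline{\lambda_f(n)}\,e\Big(\frac{an}c\Big)\widetilde V\Big(\frac nN\Big)=\frac{\eta_f\chi_D(c)N}{c|D|^{1/2}}\sum_m\lambda_f(m)\,e\Big(-\frac{m\overline{a|D|}}c\Big)V\Big(\frac{mN}{|D|c^2}\Big).$$
\end{lem}

Let $\mathcal T$ be the set of positive integers that are a square or twice a square. Each $n\geq1$ is uniquely $tq$ with $t\in\mathcal T$ and $q$ odd and squarefree. Heath-Brown \cite[Theorem 1]{HB} proved that
$$\sumflat_{q\leq X}\Big|\sumflat_{s\leq S}a_s\psi_q(s)\Big|^2\lp(X+S)\|a\|^2.$$
Applying this for each $t\in\mathcal T$ gives
\begin{equation}\label{HB}
\sum_{n\leq X}\Big|\sumflat_{s\leq S}a_s\psi_n(s)\Big|^2\lp(X+SX^{1/2})\|a\|^2.
\end{equation}

\subsection{Primitive Vectors}
The relation $n\mid\det(v,v')$ divides $\V$ into finitely many \emph{classes modulo $n$}. A class $\xi$ with representative $v_\xi$ is the intersection of $\V$ with the lattice $\Lambda_\xi=\Z v_\xi+n\Z^2$, which has index $n$. We have
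$$E_n(\alpha)=\sum_\xi\Big|\sum_v\sigma_n(v,v_\xi)\alpha_v\Big|^2,$$
so $E_n$ is positive semidefinite. All of this is invariant under $GL_2(\Z)$.

For $Q>1/2$, let $\N(Q,A,Y)$ and $\M(Q,A,Y)$ be the suprema of the left sides of \eqref{C1} and \eqref{C2}, over all bodies of type $(A,Y)$ and all $\alpha$ with $\|\alpha\|=1$. Then $\N\leq\M$, and both are non-decreasing in $A$ and $Y$.

\begin{lem}\label{box}
Let $K$ have type $(A,Y)$ and contain a non-zero lattice point. There is $Y_1\in[2,2Y]$ such that, after a change of basis of $\Z^2$, every lattice point $(c,d)\in K$ satisfies
$$|c|\leq\min(A/Y_1,Y_1),\qquad|d|\leq Y_1.$$
In particular $|K\cap\Z^2|\ll A+Y$ and $|K\cap\V|\ll1+A$.
\end{lem}

\begin{proof}
Let $A_K$ be the area of $K$, and let $b_1,b_2$ be a basis of $\Z^2$ attaining the successive minima $\lambda_1\leq\lambda_2$ of $K$. Minkowski's theorem gives $\lambda_1\lambda_2A_K\leq4$. Also $|\det(u,v)|\leq A_K/2$ for $u,v\in K$. Hence $db_1+cb_2\in K$ implies $|c|\leq\lambda_1A_K/2$ and $|d|\leq\lambda_2A_K/2$. Take $Y_1=2/\lambda_1$.
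\end{proof}

Applying the lemma to $\Lambda_\xi$, we see that
\begin{equation}\label{count}
\text{a body of area }A\text{ contains }O(1+A/n)\text{ vectors of each class modulo }n.
\end{equation}
By Cauchy's inequality it follows that $\M(Q,A,Y)\ll Q+A$.

\begin{lem}\label{sub}
Let $\alpha$ be supported in a body of type $(A,Y)$, and let $t\geq1$ be an integer. There are sequences $\alpha^\xi$, each supported in a body of type $(A/t,Y)$, such that $\sum_\xi\|\alpha^\xi\|^2=\|\alpha\|^2$ and $E_{tn}(\alpha)=\sum_\xi E_n(\alpha^\xi)$ for all $n$. Consequently
\begin{equation}\label{MN}
\M(Q,A,Y)\leq\sum_{t\in\mathcal T,\ t<2Q}\N(Q/t,A/t,Y).
\end{equation}
\end{lem}

\begin{proof}
Let $\xi$ run over the classes modulo $t$. Identify $\Lambda_\xi$ with $\Z^2$ and put $\alpha^\xi_v=\sigma_t(v,v_\xi)\alpha_v$. The identification divides areas and determinants by $t$, up to sign. Thus $tn\mid\det(v,v')$ if and only if $v,v'$ lie in the same $\Lambda_\xi$ and are equivalent modulo $n$ there. In that case $v\equiv\lambda v'\pmod{tn\Z^2}$ and $v\equiv\mu v'\pmod{n\Lambda_\xi}$, with $\lambda\equiv\mu\pmod n$. Hence $\psi_{tn}(\lambda)=\sigma_t(v,v_\xi)\sigma_t(v',v_\xi)\psi_n(\mu)$, as required.
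\end{proof}

\begin{lem}\label{split}
For $J\geq1$ we have $\M(Q,A,Y)\ll J\M(Q,A/J,Y)$.
\end{lem}

\begin{proof}
Cut $K$ by rays from the origin into $\lceil6J\rceil$ sectors of equal area. Each sector $S$ is convex. The convex hull of $S\cup-S$ lies in $K$ and in $S-S$, and the area of $S-S$ is at most six times that of $S$. So this hull has type $(A/J,Y)$. Split $\alpha$ accordingly and apply Cauchy's inequality.
\end{proof}

The next lemma is a form of the multiplicativity of Kubota's symbol \cite{Ku}.

\begin{lem}\label{recip}
There are a function $\kappa:\V\to\{\pm1\}$ and a partition of $\V$ into $16$ sets such that any two distinct vectors $v,v'$ in the same set satisfy $m=\det(v,v')\neq0$ and $\sigma_{|m|}(v,v')=\kappa(v)\kappa(v')$.
\end{lem}

\begin{proof}
Sort the vectors $(c,d)$ with $d$ odd by the sign of $d$ and by $d$ modulo $8$. Sort the others in the same way by $c$. No set contains both $v$ and $-v$. By symmetry, it suffices to treat $v=(c,d)$ and $v'=(c',d')$ with $d,d'$ odd, positive and congruent modulo $8$. Here we take $\kappa(v)=\leg cd$.

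Put $g=(d,d')$, $d=gd_1$, $d'=gd_1'$ and $m_1=m/g=cd_1'-c'd_1$. Then $(m_1,d_1d_1')=1$ and $d_1\equiv d_1'\pmod8$. If $v\equiv\lambda v'\pmod m$, then $c\equiv\lambda c'\pmod g$ and $d_1\equiv\lambda d_1'\pmod{m_1}$. Therefore
$$\psi_{|m|}(\lambda)=\leg{cc'}g\psi_{|m_1|}(d_1d_1').$$
Since $d_1d_1'\equiv1\pmod8$, quadratic reciprocity gives
$$\psi_{|m_1|}(d_1d_1')=\leg{m_1}{d_1d_1'}=\leg{cd_1'}{d_1}\leg{-c'd_1}{d_1'}=\leg c{d_1}\leg{c'}{d_1'},$$
where the last step uses $d_1\equiv d_1'\pmod4$.
\end{proof}

\subsection{The Dual Form}
For odd squarefree $q$, let $\mathcal V_q$ be the space of functions $\Phi$ on $\V$ such that $\Phi(v)=\sigma_q(v,v')\Phi(v')$ whenever $q\mid\det(v,v')$. Its norm is given by $\|\Phi\|^2=\sum_\xi|\Phi(v_\xi)|^2$. By duality, $\N(Q,A,Y)$ is the best constant in the inequality
\begin{equation}\label{dual}
\sum_{v\in K\cap\V}\Big|\sumflat_{q\sim Q}\Phi_q(v)\Big|^2\leq\N(Q,A,Y)\sumflat_{q\sim Q}\|\Phi_q\|^2
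\end{equation}
for all $\Phi_q\in\mathcal V_q$ and all $K$ of type $(A,Y)$.

For $q=gr$ and $\xi$ modulo $r$, choose $v_{g,\xi}\in\V$ congruent to $(0,1)$ modulo $g$ and to $(1,\xi)$ modulo $r$. These vectors represent all the classes modulo $q$. Define
\begin{equation}\label{bdef}
b_{g,r}(m)=r^{-1/2}\sum_{\xi\bmod r}\Phi_q(v_{g,\xi})e(-m\xi/r).
\end{equation}
Then $\|\Phi_q\|^2=\sum_{gr=q}\sum_{m\bmod r}|b_{g,r}(m)|^2$. For $(c,d)\in\V$ with $(c,q)=g$ we have
\begin{equation}\label{expand}
\Phi_q(c,d)=\leg dg\leg cr r^{-1/2}\sum_{m\bmod r}b_{g,r}(m)e\Big(\frac{md\bar c}r\Big).
\end{equation}
We say that $\Phi_q$ has \emph{depth} $H$ if $b_{g,r}(m)=0$ whenever $r/(m,r)<H$. Every $\Phi_q$ has depth $1$.

\section{The Deduction of Theorems \ref{thmA} and \ref{thmB} from Proposition \ref{main}}\label{deduce}

\begin{proof}[Proof of Theorem \ref{thmA}]
For the upper bound, take $F_D=\sum_{f\in H_k(D)}b_ff$ in Proposition \ref{main}. By \eqref{facts}, $\langle F_D,F_D\rangle\lp|D|\sum_f|b_f|^2$. Duality and a dyadic decomposition in $|D|$ give the result.

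Now let $k\geq2$. A single fixed form gives $\Delta(\mathcal F_k(Q),N)\gg N$. So we may assume that $N\leq Q^4$ and that $Q$ is large in terms of a small $\delta>0$. Let $\mathcal S$ consist of the $f\in H_k(D)$ for which $|D|$ is a prime in $[0.9Q,Q]$. Then $|\mathcal S|\gg Q^2/\log Q$, and the sequence supported at $n=1$ gives $\Delta(\mathcal F_k(Q),N)\geq|\mathcal S|$.

Put $N_0=N^{1-\delta}$. If $N_0<Q^{1+\delta}$, this already suffices, up to a factor $Q^{O(\delta)}$. Otherwise we use sequences of the form
$$a_n=\widetilde V\Big(\frac n{N_0}\Big)\sum_{c\ll\sqrt{N_0}}\ \sideset{}{^*}\sum_{a\bmod c}\gamma_{a,c}\,e\Big(\frac{an}c\Big).$$
Their terms with $n>N$ are negligible. The dual of the classical large sieve, applied on intervals of length $N_0$, gives $\|a\|^2\ll N_0\sum|\gamma_{a,c}|^2$.

\emph{The range $Q^{1+\delta}\leq N_0\leq Q^{2+\delta}$.}
Let $X=(N_0/Q)^{1/2}$, and let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $[X,1.1X]$. Take $c=p\in\mathcal P$ and $\gamma_{a,p}=p^{-1/2}\leg ap$, so that $\|a\|^2\ll N_0|\mathcal P|$. For $f\in\mathcal S$ we have $p\nmid D$ and $N_0/(|D|p^2)\in[0.82,1.12]$. Thus only $m=1$ occurs in Lemma \ref{vor}. The sum over $a$ equals $\leg{-|D|}p=\chi_D(p)$, which cancels the factor $\chi_D(p)$ in that lemma. Hence
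$$\Big|\sum_na_n\overline{\lambda_f(n)}\Big|=\sum_{p\in\mathcal P}\frac{N_0}{p|D|^{1/2}}\gg|\mathcal P|N_0^{1/2}.$$
It follows that $\Delta(\mathcal F_k(Q),N)\gg|\mathcal S||\mathcal P|\gg Q^{3/2}N_0^{1/2}(\log Q)^{-2}$.

\emph{The range $Q^{2+\delta}<N_0\leq Q^{4-4\delta}$.}
Let $X=N_0^{1/4}$, and let $\mathcal P$ be the set of primes in $[X,1.05X]$. Take $c=p^2$ with $p\in\mathcal P$, and $\gamma_{a,c}=p^{-1}e(\bar a/p^2)$. Again $\|a\|^2\ll N_0|\mathcal P|$ and $p\nmid D$. Lemma \ref{vor} gives
$$\sum_na_n\overline{\lambda_f(n)}=\eta_f\sum_{p\in\mathcal P}\frac{N_0}{p^3|D|^{1/2}}\sum_m\lambda_f(m)\,r_{p^2}(|D|-m)V\Big(\frac{mN_0}{|D|p^4}\Big),$$
where $r_{p^2}$ is the Ramanujan sum. The term $m=|D|$ of the inner sum is $p(p-1)\lambda_f(|D|)$, and $|\lambda_f(|D|)|=1$. Every other term has $0<\big||D|-m\big|<Q<p^2$. Its Ramanujan sum is therefore $-p$ if $m\equiv|D|\pmod p$ and $0$ otherwise. These terms contribute $O(Q^{1+\delta/4})$, while $p^2\geq Q^{1+\delta/2}$. So the whole sum has absolute value $\gg|\mathcal P|N_0X^{-1}Q^{-1/2}$, and
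$$\Delta(\mathcal F_k(Q),N)\gg|\mathcal S||\mathcal P|X^2Q^{-1}\gg QN_0^{3/4}(\log Q)^{-2}.$$

In each range we have obtained the dominant term up to a factor $Q^{O(\delta)}$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
\emph{Lower bound.} A fixed character of discriminant $-23$ gives $\Delta(\mathcal C(Q),N)\gg N$. So we may assume that $Q$ is large and $N\leq Q^3$. Let $D=-p$ for a prime $p\equiv3\pmod4$ in $(Q/2,Q]$. The class number $h$ is odd, and $h\gg_\epsilon Q^{1/2-\epsilon}$ by Siegel's theorem. Since $(m)$ is a principal ideal of norm $m^2$, orthogonality gives
$$\sum_{\chi\neq1}\lambda_\chi(m^2)\geq h-\tau(m^2)\geq h/2\qquad(m^2\leq N).$$
Let $a_n$ be the indicator function of the squares. By Cauchy's inequality, the characters of discriminant $-p$ contribute $\gg hN$, while $\|a\|^2\leq N^{1/2}$. Summing over $p$ gives the lower bound.

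\emph{Short sums.} The ideals of norm at most $M$ in a given class correspond to lattice points in an ellipse of type $(2\pi M|D|^{-1/2},M^{1/2})$. By Lemma \ref{box} there are $O(M|D|^{-1/2}+M^{1/2})$ of them. Orthogonality, Cauchy's inequality and the bound $h\lp|D|^{1/2}$ now give, for each fixed $D$,
\begin{equation}\label{fixedD}
\sum_\chi\Big|\sum_{n\leq M}a_n\lambda_\chi(n)\Big|^2\lp\big((|D|M)^{1/2}+M\big)\|a\|^2.
\end{equation}
We sum this over $D$ if $M\leq Q$, and we use Theorem \ref{thmA} with $k=1$ if $M>Q$. In both cases
\begin{equation}\label{short}
\Delta(\mathcal C(Q),M)\lp Q^{3/2}M^{1/2}+Q^{1/2}M.
\end{equation}
This proves the upper bound for $N\ll Q^2$.

\emph{Long sums.} It remains to treat the characters with $|D|\sim Q$ when $N\geq Q^2$. We may assume that all the $D$ have the same $2$-part in their factorization into prime discriminants $p^*$. We use duality and Rankin--Selberg convolutions as in \cite{DK,Di}, and positivity of their coefficients as in \cite{PT}.

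Let $\nu_\chi$ be the completely multiplicative function with $\nu_\chi(p)=\lambda_\chi(p)\chi_{D/p^*}(p)\in\{\pm1\}$ for $p\mid D$, and $\nu_\chi(p)=0$ for $p\nmid D$. Put
$$A_\chi(n,d,l)=\lambda_\chi(n)\chi_D(d)\nu_\chi(l),\qquad c_{\chi,\chi'}(m)=\sum_{nd^2l=m}A_\chi(n,d,l)A_{\chi'}(n,d,l).$$
Let $W(x)=2K_0(4\pi\sqrt x)$. This function is positive and decreasing, and its Mellin transform is $(2\pi)^{-2s}\Gamma(s)^2$. Keeping only the terms with $d=l=1$ shows that
\begin{equation}\label{pos}
\sum_{n\leq N}\Big|\sum_\chi b_\chi\lambda_\chi(n)\Big|^2\ll\sum_{\chi,\chi'}b_\chi\overline{b_{\chi'}}\sum_mc_{\chi,\chi'}(m)W(m/N).
\end{equation}
For the pairs with $D=D'$ we apply the dual of \eqref{fixedD} for each $d$ and $l$. Since $\sum_{l\mid D^\infty}l^{-1/2}\lp1$, these pairs contribute $\lp N\|b\|^2$.

For $D\neq D'$ write $D=GD_1$ and $D'=GD_2$, where $G$ is the product of the common prime discriminants. As $|D|,|D'|\sim Q$, the condition $D\neq D'$ is equivalent to $|G|<Q$. Let $\rho,\rho'$ be the two-dimensional Galois representations induced by $\chi,\chi'$. We claim that
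$$L(s,\rho\otimes\rho')=\sum_mc_{\chi,\chi'}(m)m^{-s}.$$
At $p\nmid DD'$ this is the usual Rankin--Selberg identity. At $p\mid D$, the restriction of $\rho$ to the decomposition group is $\mu\oplus\mu\chi_D$, where $\mu$ is unramified and $\mu(p)=\lambda_\chi(p)$. The inertia invariants of $\rho\otimes\rho'$ are therefore $\mu\otimes\rho'$ if $p\nmid D'$, and $\mu\mu'\oplus\mu\mu'\chi_{D_1D_2}$ if $p\mid G$. The case $p\mid D'$ is symmetric, and the claim follows.

Now $L(s,\rho\otimes\rho')$ is the $L$-function of an unramified Hecke character of $\mathbb Q(\sqrt D,\sqrt{D'})$, which is non-trivial because $\rho\not\cong\rho'$. This field is totally complex, with discriminant $R^2$, where $R=|DD'/G|$. The root number is $1$, since $\rho\otimes\rho'$ is orthogonal \cite{FQ}. Hence $R^s(2\pi)^{-2s}\Gamma(s)^2L(s,\rho\otimes\rho')$ is entire and invariant under $s\mapsto1-s$. This gives
$$\sum_mc_{\chi,\chi'}(m)W\Big(\frac mN\Big)=\frac NR\sum_mc_{\chi,\chi'}(m)W\Big(\frac{mN}{R^2}\Big).$$
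On the right, the terms with $m>M_G=P^\epsilon Q^4G^{-2}N^{-1}$ are negligible. We separate $D$, $D'$ and $m$ by Mellin inversion on $\Re s=1/\log P$, and we detect $(D_1,D_2)=1$ by $\sum_{u\mid(D_1,D_2)}\mu(u)$, with $\mu$ now the M\"obius function. By Cauchy's inequality, the pairs with $D\neq D'$ contribute to \eqref{pos} an amount
$$\lp\sum_{G,u}\frac{N|G|}{Q^2}\sup_{|b'_\chi|\leq|b_\chi|}\ \sum_{nd^2l\leq M_G}\Big|\sum_{\chi:\ Gu\mid D}b'_\chi A_\chi(n,d,l)\Big|^2.$$
Since $M_G\leq P^\epsilon Q^2$, the dual of \eqref{short} bounds the sum over $n$, for fixed $d$ and $l$, by
$$P^{O(\epsilon)}Q^{3/2}\Big(\frac{M_G}{d^2l}\Big)^{1/2}\sum_{\chi:\ Gu\mid D,\ l\mid D^\infty}|b_\chi|^2.$$
The sums over $d$, $l$, $G$ and $u$ cost a factor $\lp1$. The total is $\lp Q^{3/2}N^{1/2}\|b\|^2$, as required.
\end{proof}

\section{A Sketch Proof of Proposition \ref{main}}\label{sketch}
This section is only a guide to the proof. We ignore common factors and powers of $P^\epsilon$, and we take $|D|=q$ odd.

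\textbf{Step 1. Folding a strip.} The sum over $n$ is bounded by the integral of $|\sum_DF_D|^2y^k$ over the strip $y\geq1/N$. We fold the strip onto the fundamental domain of $SL_2(\Z)$. The points above a given $z$ correspond to the primitive vectors in an ellipse of type $(\pi N,\sqrt{Ny})$. On these vectors $F_D$ becomes an element of $\mathcal V_q$.

\textbf{Step 2. Removing the cusp.} If $Ny\leq Q^2$, then \eqref{C1} suffices. For larger $y$, the term $(AY)^{1/2}$ is too big. It comes from frequencies $m/r$ in \eqref{expand} with small denominator. These are negligible for cusp forms, which have depth about $y$.

\textbf{Step 3. Switching the divisor.} To prove Theorem \ref{thmC}, write $|\det(v,v')|=nl$. By Lemma \ref{recip}, $\sigma_n(v,v')=\kappa(v)\kappa(v')\sigma_l(v,v')$. This replaces the pair $(Q,A)$ by $(A/Q,A)$.

\textbf{Step 4. Exchanging the modulus with a coordinate.} In a box with sides $X\leq Y$ and area $A$, summing \eqref{expand} over $d$ produces the same problem for the vectors $(m,r)$ and the moduli $c$. This replaces $(Q,A)$ by $(X,Q^2X/Y)$.

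\textbf{Step 5. Iterating.} Steps 3 and 4 both invert the ratio $Q^2/A$. If this ratio is at least $P^\epsilon$, then together they reduce the area by a factor $P^\epsilon$. After $O(1/\epsilon)$ rounds the problem is trivial. The range $A\approx Q^2$ is reached by Lemma \ref{split}, with a loss that occurs only once.

\section{The Proof of Proposition \ref{main}}\label{proof}
In this section we assume Theorem \ref{thmC} and Corollary \ref{corbox}. Write $|D|=2^jq$ with $q$ odd and $j\in\{0,2,3\}$. We may fix $j$, so that $q$ determines $D$. After replacing $Q$ by $Q/2^j$, we have $q\sim Q$.

\subsection{Step 1. Folding a strip}
We start as in Duke \cite{Du}. Let
$$I=\int_{1/N}^\infty\int_0^1\Big|\sum_DF_D(z)\Big|^2y^k\,d\mu=\sum_n\Big|\sum_D\rho_D(n)\Big|^2\int_{n/N}^\infty e^{-4\pi y}y^{k-2}\,dy.$$
It suffices to bound $I$. For $v=(c,d)\in\V$, choose $\gamma_v\in SL_2(\Z)$ with bottom row $v$, and put $F_{D,v}=F_D|_k\gamma_v$. This does not depend on the choice of $\gamma_v$. Let $\mathcal D$ be the standard fundamental domain of $SL_2(\Z)$. Then
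\begin{equation}\label{fold}
I=\frac12\int_{\mathcal D}\ \sum_{v\in K_z\cap\V}\Big|\sum_DF_{D,v}(z)\Big|^2y^k\,d\mu,\qquad K_z=\{(c,d)\in\R^2:|cz+d|^2\leq Ny\}.
\end{equation}
For $z\in\mathcal D$ we have $|cz+d|\geq1$ on $\V$. So $K_z$ has type $(\pi N,\sqrt{Ny})$.

\subsection{Step 2. Passing to the spaces $\mathcal V_q$}
If $v\equiv\lambda v'\pmod{|D|}$, then $\gamma_v\gamma_{v'}^{-1}\in\Gamma_0(|D|)$, and hence $F_{D,v}=\chi_D(\lambda)F_{D,v'}$. Let
$$\Theta_D(z)=y^k\sum_\xi|F_{D,v_\xi}(z)|^2,$$
where $\xi$ runs over the classes modulo $|D|$. This function is $SL_2(\Z)$-invariant, and $\int_{\mathcal D}\Theta_D\,d\mu=\langle F_D,F_D\rangle$.

We may restrict \eqref{fold} to the vectors $v\equiv\omega\pmod8$, for a fixed $\omega\in\V$. Every class modulo $q$ contains such vectors, and $\chi_D(\lambda)=\psi_q(\lambda)$ for $\lambda\equiv1\pmod8$. So there is a unique $\Phi_q^z\in\mathcal V_q$ with
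$$\Phi_q^z(v)=y^{k/2}F_{D,v}(z)\qquad(v\equiv\omega\bmod8),$$
and $\|\Phi_q^z\|^2\leq\Theta_D(z)$. It is now enough to bound the integral over $\mathcal D$ of
$$\Sigma(z)=\sum_{v\in K_z\cap\V}\Big|\sum_q\Phi_q^z(v)\Big|^2.$$

\subsection{Step 3. Treating the points with $Ny\leq Q^2$}
Here \eqref{C1} and \eqref{dual} give
$$\Sigma(z)\lp\big(Q+(QN)^{1/2}+N/Q\big)\sum_D\Theta_D(z),$$
which is acceptable. For every $z$, the two vectors with $c=0$ contribute $O(Q\sum_D\Theta_D(z))$ by Cauchy's inequality. It remains to treat $Ny>Q^2$ and $c\neq0$. This forces $y\leq N$.

\subsection{Step 4. Using cuspidality}
Choose the vectors $v_{g,\xi}$ in \eqref{bdef} to be congruent to $\omega$ modulo $8$. The coefficient $b_{g,r}(m)$ of $\Phi_q^z$ is then $y^{k/2}h(z)$, where
$$h(z)=r^{-1/2}\sum_{\xi\bmod r}F_{D,v_{g,\xi}}(z)e(-m\xi/r).$$
We have $F_{D,(c,d)}(z+8)=F_{D,(c,d+8c)}(z)$. Thus $z\mapsto z+8$ replaces $v_{g,\xi}$ by $v_{g,\xi+8}$, and $h(z+8)=e(8m/r)h(z)$.

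Put $r_1=r/(m,r)$. The function $h$ is holomorphic, has period $8r_1$, and tends to $0$ as $y\to\infty$. Moreover, $|h|$ has period $8$ and $y^k|h(z)|^2\leq\Theta_D(z)$. The mean value inequality therefore gives $|h(x+i)|^2\ll\langle F_D,F_D\rangle$, with a constant independent of $D$. By Schwarz's lemma in the variable $e(z/8r_1)$,
$$|b_{g,r}(m)|^2\ll y^ke^{-y/r_1}\langle F_D,F_D\rangle\qquad(y\geq1).$$
Let $H=\max(1,yP^{-\epsilon})$. The coefficients with $r_1<H$ are negligible, and deleting them does not increase $\|\Phi_q^z\|$. We may therefore assume that each $\Phi_q^z$ has depth $H$.

\subsection{Conclusion}
Put $Y=2\sqrt{Ny}$. The vectors of $K_z$ satisfy $|c|\leq\sqrt{N/y}$ and $|d|\leq Y$. Since $\Phi_q^z(-v)=\psi_q(-1)\Phi_q^z(v)$, it suffices to treat $c\sim X$, with $1\leq X\leq\sqrt{N/y}$ a power of $2$. Then $X\leq Y$, $XY\leq2N$ and $Y>Q$, so that
$$\frac{YX^{1/2}}H\ll P^\epsilon N^{3/4},\qquad XY^{1/2}\ll N^{3/4},\qquad QX^{1/2}\leq(QXY)^{1/2}\ll(QN)^{1/2}.$$
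By Corollary \ref{corbox}, these vectors contribute
$$\ll P^{O(\epsilon)}\big(N/Q+N^{3/4}+(QN)^{1/2}\big)\sum_D\Theta_D(z)$$
to $\Sigma(z)$. Integration over $\mathcal D$ proves Proposition \ref{main}. \qed

\section{The Estimation of Sums over Boxes}\label{boxes}
Let $Q>1/2$, $H\geq1$ and $1\leq X\leq Y$. For each odd squarefree $q\sim Q$ let $\Phi_q\in\mathcal V_q$ have depth $H$, and suppose that $\sum_q\|\Phi_q\|^2=1$. We study
$$\Sigma=\sum_{c\sim X}\ \sum_{\substack{|d|\leq Y\\(c,d)=1}}\Big|\sumflat_{q\sim Q}\Phi_q(c,d)\Big|^2.$$

\begin{lem}\label{transp}
We have
$$\Sigma\lp\frac{XY}Q+\frac{YX^{1/2}}H+\max_{g,S}\frac{gSY}Q\,\M\Big(\frac Xg,\ \frac{8Q^2X}{g^3S^2Y},\ \frac{3Q}{gS}\Big).$$
The maximum is over the positive integers $g<2X$ and $S$ with $gS\leq QY^{-1/2}$, and is $0$ if there are none.
\end{lem}

\begin{proof}
Insert \eqref{expand} and apply Cauchy's inequality to the sum over $g\mid c$. This gives $\Sigma\lp\sum_g\Sigma_g$, where $R=Q/g$ and
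$$\Sigma_g=\sum_{\substack{c\sim X\\g\mid c}}\ \sum_{|d|\leq Y}\Big|\sumflat_{\substack{r\sim R\\(r,c)=1}}\leg cr r^{-1/2}\sum_{m\bmod r}b_{g,r}(m)e\Big(\frac{md\bar c}r\Big)\Big|^2.$$
Put $B_g=\sum_r\sum_{m\bmod r}|b_{g,r}(m)|^2$, so that $\sum_gB_g=1$.

\emph{Summing over $d$.} We use Gallagher's argument \cite{Ga}. Let $\eta=X/2Y$ and $\delta=\eta/c$, so that $1/4Y<\delta\leq1/2Y$. For real $\theta_j$ and complex $\gamma_j$, consider the periodic function
$$\theta\longmapsto\sum_j\gamma_j\,\#\{i\in\Z:\theta\leq\theta_j+i\leq\theta+\delta\}.$$
For $|d|\leq Y$, its integral against $e(d\theta)$ has absolute value at least $\frac{2\delta}\pi|\sum_j\gamma_je(d\theta_j)|$. We apply Bessel's inequality, with the fractions $m\bar c/r$ as the $\theta_j$.

Write $\theta=(t-\xi)/c$, with $t\in[0,1)$ and $\xi=0,\dots,c-1$. The condition on $i$ becomes $m'/r\in[t,t+\eta]$, where $m'=mc\bar c+icr+\xi r$. As $m$ runs modulo $r$ and $i$ over $\Z$, the number $m'$ runs once over the integers congruent to $\xi r$ modulo $c$. Also $m'\equiv m\pmod r$. Therefore
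\begin{equation}\label{gall}
\Sigma_g\ll\frac{Y^2}X\int_0^1\sum_{\substack{c\sim X\\g\mid c}}\ \sum_{\xi\bmod c}\Big|\sumflat_{r\sim R}\ \sum_{\substack{m\equiv\xi r\ (c)\\t\leq m/r\leq t+\eta}}\leg cr r^{-1/2}b_{g,r}(m)\Big|^2dt.
\end{equation}

\emph{Passing to primitive vectors.} Sort $c$ into four sets, by the parity of its $2$-adic valuation and by its odd part modulo $4$. On each set, quadratic reciprocity gives $\leg cr=\iota(r)\psi_c(r)$, with a sign $\iota(r)$ independent of $c$.

Write $(m,r)=su$, where the left side denotes a vector, $s\geq1$ is odd and squarefree, and $u=(m_1,r_1)\in\V$. At the cost of logarithms we may restrict to $s\sim S$, with $S$ a power of $2$. The depth condition gives $S<2R/H$. The inner sum in \eqref{gall} becomes
$$\sumflat_{s\sim S}\psi_c(s)\sum_{u\in\V}\sigma_c\big(u,(\xi,1)\big)\beta_s(u),$$
where $\beta_s(u)=\iota(r)r^{-1/2}b_{g,r}(m)$ if $r\sim R$ and $t\leq m/r\leq t+\eta$, and $\beta_s(u)=0$ otherwise. Each $\beta_s$ is supported in the parallelogram
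$$|r_1|\leq2R/S,\qquad|m_1-tr_1|\leq2\eta R/S,$$
which has type $(8R^2X/S^2Y,\ 3R/S)$. Put $\|\beta\|^2=\sum_s\|\beta_s\|^2$. By periodicity in $m$,
\begin{equation}\label{mass}
\frac{Y^2}X\int_0^1\|\beta\|^2dt\leq\frac{Y^2}X\cdot\frac\eta RB_g=\frac Y{2R}B_g.
\end{equation}
Let $U$ denote the resulting integrand in \eqref{gall}, with the sum over $c$ extended again to all multiples $c=gn\sim X$.

\emph{Small $S$.} Suppose that $S\leq RY^{-1/2}$. By Cauchy's inequality in $s$, and by Lemma \ref{sub} for the factor $g$,
$$U\leq S\sum_s\sum_{n\sim X/g}E_{gn}(\beta_s)\leq S\,\M\Big(\frac Xg,\frac{8R^2X}{gS^2Y},\frac{3R}S\Big)\|\beta\|^2.$$
Together with \eqref{mass}, this gives the last term of the lemma.

\emph{Large $S$.} Suppose that $S>RY^{-1/2}$. The parallelogram has area at most $8X$, so by \eqref{count} it contains $O(1)$ vectors of each class modulo $c$. Cauchy's inequality in $u$ and \eqref{HB} give
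$$U\ll\sum_u\sum_{n\sim X/g}\Big|\sumflat_{s\sim S}\psi_n(s)\psi_g(s)\beta_s(u)\Big|^2\lp\Big(\frac Xg+SX^{1/2}\Big)\|\beta\|^2.$$
Since $S<2R/H$, this and \eqref{mass} give the first two terms.
\end{proof}

Write $\M(C,A',Y')$ for the expression in Lemma \ref{transp}, and put $w=gSY/Q$. Direct calculation gives
\begin{equation}\label{terms}
\begin{gathered}
wC=\frac{SXY}Q\leq XY^{1/2},\qquad w(CA')^{1/2}\ll XY^{1/2},\\
w(A'Y')^{1/2}\ll(QXY)^{1/2},\qquad wA'C^{-1/2}\ll QX^{1/2}.
\end{gathered}
\end{equation}
Inserting \eqref{C2} therefore yields the following. This corollary is not used in the proof of Theorem \ref{thmC}.

\begin{cor}\label{corbox}
We have
$$\Sigma\lp\frac{XY}Q+\frac{YX^{1/2}}H+XY^{1/2}+(QXY)^{1/2}+QX^{1/2}.$$
\end{cor}

\section{The Proof of Theorem \ref{thmC}}\label{sieve}
We first exchange the modulus with the complementary divisor.

\begin{lem}\label{switch}
There is an absolute constant $C_0$ such that
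$$\M(Q,A,Y)\lp Q+\sum_{L\leq A/Q}\M(L,16LQ,C_0Y),$$
where $L$ runs over $1,2,4,\dots$.
\end{lem}

\begin{proof}
Let $K$ have type $(A,Y)$, with $Y\geq1$. By John's theorem there are real linear coordinates of determinant $1$ in which
$$[-\rho/2,\rho/2]^2\subset K\subset[-\rho,\rho]^2$$
for some $\rho$. Non-zero lattice points then have sup-norm at least $\rho/2Y$. We split $\alpha$ into $O(\log2Y)$ pieces and use Cauchy's inequality. After a symmetry of the square, we may thus assume that $\alpha$ is supported in one of the sets of Lemma \ref{recip}, and on vectors $v=(x,xu)$ with $x\sim\rho_1\leq\rho$ and $|u|\leq1$.

Let $\phi\geq0$ be smooth, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Put $\beta=\kappa\alpha$. If $|\det(v,v')|=nl$, then Lemma \ref{recip} gives $\sigma_n(v,v')=\kappa(v)\kappa(v')\sigma_l(v,v')$. Hence
\begin{equation}\label{sw}
\sum_n\phi\Big(\frac nQ\Big)E_n(\alpha)=O(Q\|\alpha\|^2)+\sum_{l\geq1}\sum_{v,v'}\phi\Big(\frac{|\det(v,v')|}{lQ}\Big)\sigma_l(v,v')\beta_v\overline{\beta_{v'}}.
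\end{equation}
Only $l\leq A/Q$ occur, since $|\det(v,v')|\leq A/2$.

Consider the terms with $l\sim L$, and put $\eta=LQ/\rho_1^2$. We have $|\det(v,v')|=xx'|u-u'|$. So these terms vanish unless $\eta\leq16$ and $|u-u'|\leq6\eta$. Let $\beta^j$ be the restriction of $\beta$ to $j\eta\leq u<(j+1)\eta$. Only the pairs $\beta^j,\beta^{j'}$ with $|j-j'|\leq7$ interact. Each non-zero $\beta^j$ is supported in the parallelogram
$$\{(x,y):|x|\leq2\rho_1,\ |y-j\eta x|\leq2\eta\rho_1\}.$$
This has area $16LQ$ and lies in $C_0K$, so it has type $(16LQ,C_0Y)$.

The weight in \eqref{sw} equals $\Omega(x/\rho_1,\ x'/\rho_1,\ (u-u')/\eta,\ l/L)$, where
$$\Omega(a,a',b,\ell)=\phi(aa'|b|/\ell)\phi(a)\phi(a')\phi(\ell)$$
is a fixed smooth function of compact support. Fourier inversion separates $v$, $v'$ and $l$ at a bounded cost, and multiplies $\beta^j$ and $\beta^{j'}$ by unimodular factors independent of $l$. Since $\sigma_l$ is positive semidefinite,
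$$2\Big|\sum_{v,v'}\sigma_l(v,v')\gamma_v\overline{\gamma'_{v'}}\Big|\leq E_l(\gamma)+E_l(\gamma')$$
for any $\gamma,\gamma'$. Thus the terms with $l\sim L$ contribute $\ll\M(L,16LQ,C_0Y)\sum_j\|\beta^j\|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For an integer $j\geq0$ consider the following two statements. In both, $Z\geq1$ is arbitrary and counts as one of the size parameters. The implied constants may depend on $j$ and $\epsilon$ only.
\begin{itemize}
\item[$(\mathrm I_j)$] If $A\leq Z^j$ and $A\leq Q^2/Z$, then $\M(Q,A,Y)\lp Q+(QA)^{1/2}+(AY)^{1/2}$.
\item[$(\mathrm{II}_j)$] If $Q^2\leq Z^j$ and $A\geq ZQ^2$, then $\N(Q,A,Y)\lp A/Q+(QA)^{1/2}+(AY)^{1/2}$.
\end{itemize}
The bound $\M\ll Q+A$ gives $(\mathrm I_0)$. We show that $(\mathrm I_j)$ implies $(\mathrm{II}_j)$, and that $(\mathrm{II}_j)$ implies $(\mathrm I_{j+1})$.

\emph{From $(\mathrm I_j)$ to $(\mathrm{II}_j)$.} We use the dual form \eqref{dual}, in the basis given by Lemma \ref{box}. The vectors with $c=0$ contribute $O(Q)$, and $Q\leq A/Q$. By symmetry, it remains to treat $c\sim X$ and $|d|\leq Y_1$, where
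$$1\leq X\leq Y_1\leq2Y,\qquad\vartheta:=\frac A{XY_1}\geq1.$$
Apply Lemma \ref{transp} with $H=1$ and with $Y_1$ in place of $Y$. Its first two terms are $\ll A/Q+(AY)^{1/2}$.

Let $w\M(C,A',Y')$ be a term in the maximum. Then $A'\leq8Q^2\leq8Z^j$, and
$$\frac{ZA'}{C^2}=\frac{8ZQ^2}{gS^2XY_1}\leq\frac{8\vartheta}S.$$
Put $J=8+8\vartheta/S\leq16\vartheta$. We have $A'/J\leq Z^j$ and $A'/J\leq C^2/Z$. So Lemma \ref{split} and $(\mathrm I_j)$ give
$$\M(C,A',Y')\lp JC+J^{1/2}(CA')^{1/2}+J^{1/2}(A'Y')^{1/2}.$$
By \eqref{terms},
\begin{align*}
w\M(C,A',Y')&\lp XY_1^{1/2}+\frac{\vartheta XY_1}Q+\vartheta^{1/2}XY_1^{1/2}+(\vartheta QXY_1)^{1/2}\\
&\ll\frac AQ+(AX)^{1/2}+(QA)^{1/2}.
\end{align*}
Since $X\leq2Y$, this proves $(\mathrm{II}_j)$.

\emph{From $(\mathrm{II}_j)$ to $(\mathrm I_{j+1})$.} Let $A\leq Z^{j+1}$ and $A\leq Q^2/Z$. Lemma \ref{switch} and \eqref{MN} give
$$\M(Q,A,Y)\lp Q+\sum_{L\leq A/Q}\ \sum_{t\in\mathcal T,\ t<2L}\N\Big(\frac Lt,\frac{16LQ}t,C_0Y\Big).$$
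Here
$$\Big(\frac Lt\Big)^2\leq\frac{A^2}{Q^2}\leq\frac AZ\leq Z^j,\qquad\frac{16LQ/t}{(L/t)^2}\geq\frac QL\geq\frac{Q^2}A\geq Z.$$
So $(\mathrm{II}_j)$ applies, and each term is $\lp Q+LQ^{1/2}/t+(LQY/t)^{1/2}$. There are $O(L^{1/2})$ values of $t$, and $\sum t^{-1/2}\lp1$. The sum over $t$ is therefore
$$\lp QL^{1/2}+LQ^{1/2}+(LQY)^{1/2}\ll(QA)^{1/2}+(AY)^{1/2},$$
because $L\leq A/Q\leq Q$. This proves $(\mathrm I_{j+1})$.

\emph{Conclusion.} Both statements now hold for every $j$. Given $0<\epsilon<1$, take $Z=P^\epsilon$ and $j=\lceil2/\epsilon\rceil$, so that $Z^j\geq\max(A,Q^2)$. If $A\geq ZQ^2$, then $(\mathrm{II}_j)$ gives \eqref{C1}. If $A<ZQ^2$, then Lemma \ref{split} with $J=Z^2$ and $(\mathrm I_j)$ give
$$\N(Q,A,Y)\leq\M(Q,A,Y)\ll_\epsilon P^{3\epsilon}\big(Q+(QA)^{1/2}+(AY)^{1/2}\big).$$
This proves \eqref{C1}. Finally, \eqref{MN} and \eqref{C1} give
$$\M(Q,A,Y)\lp\sum_{t\in\mathcal T,\ t<2Q}\Big(\frac Qt+\frac{(QA)^{1/2}}t+\Big(\frac{AY}t\Big)^{1/2}+\frac AQ\Big),$$
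and \eqref{C2} follows.
\end{proof}

\end{document}
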